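\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\fa{\mathfrak{a}}
\def\fk{\mathfrak{k}}
\def\la{\langle\!\langle}
\def\ra{\rangle\!\rangle}
\def\tr{\operatorname{tr}}
\def\pf{\noindent{\bf Proof. }}
\def\eop{q.e.d.\vskip 0.1in}

\begin{document}

\title{Ruan's conjecture and Hamiltonian circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the big quantum cohomologies of the fixed components of a
Hamiltonian circle action obey a reciprocity law and add up to that of the
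ambient manifold. We deduce the blow-up formula and Ruan's conjecture on
minimal models for closed symplectic manifolds. We also deduce that isolated
fixed points force generic semisimplicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Ruan's conjecture predicts that quantum cohomology, taken up to analytic
continuation, does not depend on the choice of a minimal model (\cite{R}).
Li--Ruan established it for smooth threefolds (\cite{LR}), Lee--Lin--Wang for
simple flops (\cite{LLW}), and Chen--Li--Zhao for singular symplectic flops
(\cite{CLZ}; see also \cite{CCL}). McLean treated the small quantum products
of birational Calabi--Yau manifolds (\cite{McL}). When a birational map is not
crepant, quantum cohomology should gain or lose summands. Iritani proved this
for blow-ups of projective manifolds (\cite{I2}; see also \cite{IK},
\cite{GYY}). The summands are the \emph{atoms} of
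Katzarkov--Kontsevich--Pantev--Yu (\cite{KKPY}).

Ruan's program, however, concerns all symplectic manifolds. In that category a
birational map is a passage between two reduced spaces of a Hamiltonian circle
action (\cite{GS}, \cite{HLR}). Hu--Li--Ruan showed that such a passage
preserves uniruledness (\cite{HLR}), and McDuff showed that the total space is
uniruled (\cite{McD}). We determine what happens to the whole big quantum
cohomology. No K\"ahler structure is assumed, and the weights of the action
are arbitrary.

Let $M$ be a closed symplectic manifold. At a generic value of the parameters,
its big quantum cohomology is a product of local rings, and its quantum
connection splits accordingly. An \emph{atom} is such a summand, considered up
to scalars, changes of variables and non-archimedean analytic continuation
(Definition \ref{d-atom}). Let $[M]$ be the sum of the atoms of $M$, taken in
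the free abelian group on all atoms. Our main result is the following.

\begin{theorem}\label{main}
Let $W$ be a closed connected symplectic manifold with a Hamiltonian circle
action. For a component $F$ of the fixed set, let $c_F$ be the sum of the
weights on its normal bundle. Then
$$
\sum_F c_F\,[F]=0
\qquad\mbox{and}\qquad
[W]=\sum_F\,[F].
$$
\end{theorem}

Every term here is non-equivariant. The first identity contains the formulas
for the basic symplectic surgeries. We fix signs so that the weights are
positive at the minimum of the moment map $H$.

\begin{theorem}\label{t-surgery}
\begin{enumerate}
\item If $\tilde M$ is the blow-up of a closed symplectic manifold $M$ along a
connected closed symplectic submanifold $Z$ of real codimension $2r$, then
$[\tilde M]=[M]+(r-1)[Z]$.
\item If $V\to M$ is a complex vector bundle of rank $r$, then
$[\PP(V)]=r[M]$.
\item If the circle acts freely on a level $H^{-1}(a)\subset W$, then the
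reduced space $M_a$ satisfies $[M_a]=\sum_{H(F)<a}c_F[F]$.
\end{enumerate}
\end{theorem}

By (3), two smooth reduced spaces have the same atoms if all the walls between
them are crepant, that is, if they have $c_F=0$. The intermediate flops may be
singular.

Two symplectic manifolds are called \emph{birational} if they are joined by
deformations, blow-ups and blow-downs. We call $M$ \emph{minimal} if its genus
zero invariants vanish in all classes $\beta$ with $c_1(\beta)>0$. Examples are
the symplectic manifolds with $c_1=0$ and the K\"ahler manifolds with nef
canonical class. Ruan's conjecture holds for them in the following form.

\begin{theorem}\label{t-ruan}
Let $M$ and $M'$ be birational closed connected symplectic manifolds. If both
are minimal, then the big quantum connection of each is a single atom, and the
two atoms are equal.
\end{theorem}

The second identity of Theorem \ref{main} has consequences outside birational
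geometry.

\begin{theorem}\label{t-ss}
Let $W$ be as in Theorem \ref{main}, with $\dim W>0$.
\begin{enumerate}
\item The big quantum cohomology of $W$ is generically semisimple if and only
if that of every fixed component is.
\item If all fixed points are isolated, then it is generically semisimple, and
$W$ has a nonzero genus zero invariant with two point insertions.
\item If at least one fixed point is isolated, then it generically has a field
factor. Hence the universal cover of $\mathrm{Ham}(W)$ carries a Calabi
quasimorphism.
\end{enumerate}
\end{theorem}

Results of this kind were known for toric manifolds and for blow-ups at points
(\cite{I0}, \cite{Ba}, \cite{U}, \cite{FOOO}). For algebraic actions on
projective manifolds, the second identity of Theorem \ref{main} can also be
reached from \cite{I2}, by means of the Bia{\l}ynicki-Birula decomposition and
the Grothendieck ring of varieties. That route is not available for symplectic
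manifolds.

The proof regards the equivariant quantum cohomology of $W$ as a finite cover
of a disc, whose coordinate is the equivariant parameter $\lambda$. Over the
boundary of the disc, the sheets are those of the fixed components. The Seidel
element is an invertible function on the cover, and it grows like
$\lambda^{c_F}$ on a sheet of $F$. So the exponents add up to zero on each
irreducible component. The idea that Seidel operators govern the quantum
cohomology of quotients is due to Teleman (\cite{Te}), and it underlies
\cite{I2}. We take from \cite{I2} the combination of shift operators,
localization and quantum Riemann--Roch. We replace its Fourier transforms by a
trace identity, which never refers to a quotient. This is why arbitrary weights
cause no trouble.

The results have the following limits. They concern genus zero and generic
parameters. Unlike \cite{I2}, we do not compare Poincar\'e pairings or
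connections in the $z$-direction. The two ends of a birational map must be
manifolds, so the orbifold theorem of \cite{CLZ} is not a special case.

In \S\ref{s2} we state, without proof, the foundational results that we use.
Atoms are defined in \S\ref{s3}. In \S\ref{s4} we identify the sheets of the
cover, and in \S\ref{s5} we prove the key vanishing result. The theorems are
proved in \S\ref{s6}.

\section{Equivariant Gromov--Witten theory and the localization formula}
\label{s2}

Cohomology has complex coefficients, and $|\alpha|$ is half the degree of
$\alpha$. We use the genus zero descendant invariants of closed symplectic
manifolds, equivariant under a Hamiltonian torus action. They are deformation
invariant, and they satisfy the dimension, string, dilaton, divisor and
splitting axioms and the virtual localization formula. For the symplectic
construction see \cite{CL} and \cite{Hi}.

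\subsection{The equivariant quantum product}\label{s21}
Let $W$ be as in Theorem \ref{main}, of dimension $2m$. We assume that the
action is nontrivial, since otherwise there is nothing to prove. The ring
$H^*_{S^1}(W)$ is free over $\C[\lambda]$ and its Poincar\'e pairing is
perfect. Once $\lambda$ is inverted, restriction to the fixed set is an
isomorphism.

Let $c$ be the equivariant first Chern class. It restricts to $c_F\lambda$ at a
point of $F$. Since $c_F$ has opposite signs at the two extrema of $H$, the
class $c$ is not a multiple of $\lambda$. So there is a homogeneous basis
$\{\phi_a\}$ with
$$
\phi_0=1,\qquad c=\sum_a c^a\phi_a,\quad c^a\in\C .
$$
Put $\tau=\sum_{a\ne0}\tau_a\phi_a$ and $\partial_a=\partial/\partial\tau_a$.
The odd variables serve only to take first derivatives, and are then set to
zero. Write
$$
\la\alpha_1,\ldots,\alpha_k\ra=\sum_{\beta,n}\frac{T^{\omega(\beta)}}{n!}
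\langle\alpha_1,\ldots,\alpha_k,\tau,\ldots,\tau\rangle_{0,k+n,\beta}.
$$
The quantum product and the fundamental solution $L=L(\lambda,z)$ are given by
$$
(\alpha*\alpha',\alpha'')=\la\alpha,\alpha',\alpha''\ra,\qquad
(L\alpha,\alpha')=(\alpha,\alpha')+\la\alpha,\tfrac{\alpha'}{z-\psi}\ra .
$$
With $C_a=\phi_a*$, one has (\cite{G1})
\begin{equation}\label{e-L}
z\partial_aL=LC_a,\qquad
(L(\lambda,-z)\alpha,L(\lambda,z)\alpha')=(\alpha,\alpha').
\end{equation}
The operators $D_a=z\partial_a+C_a$ for even $a$ commute, and they form the
\emph{quantum connection}. Finally, set
$$
\E^a=c^a+(1-|\phi_a|)\tau_a,\qquad \E=\sum_{a\ne0}\E^a\partial_a,\qquad
E=\sum_{a\ne0}\E^aC_a .
$$

\subsection{The localization formula}\label{s22}
Fix an invariant compatible almost complex structure. An equivariant invariant
is a sum of integrals over the fixed loci of the moduli space, with the
integrand divided by the Euler class of the virtual normal bundle.

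A component of a fixed stable map either lies in some $F$ or covers a gradient
sphere of $H$. Suppose that the smoothing of a node has nonzero weight. Then
the fixed locus, its virtual class and its normal bundle split at this node as
in \cite{GP}, and the smoothing contributes $1/(-\psi-\psi')$. By localization,
the coefficient of each monomial $T^r\tau^I$ in $L$ is a rational function of
$\lambda$ and $z$.

\subsection{Twisted invariants}\label{s23}
Let $N=\bigoplus_wN_w$ be the normal bundle of $F$, decomposed by weight. The
\emph{twisted} invariants of $F$ are defined by inserting the inverse
equivariant Euler class of the index bundle of $N$. For the twisted or the
untwisted theory, Givental's cone consists of the series
\begin{equation}\label{e-cone}
z+t(z)+\sum_{\beta,n,b}\frac{T^{\omega(\beta)}}{n!}
\Big\langle\frac{\varphi_b}{z-\psi},t(-\psi),\ldots,t(-\psi)
\Big\rangle_{0,n+1,\beta}\varphi^b .
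\end{equation}
Here $\{\varphi_b\}$ and $\{\varphi^b\}$ are dual bases for the pairing of the
theory, and $t(z)$ is a power series in $z$ with formally small coefficients.
Each tangent space of the cone has the form $L(\sigma)H^*(F)[[z]]$, where
$L(\sigma)$ is the fundamental solution of the theory at a unique parameter
$\sigma$. The tangent space at $f$ contains $f/z$ (\cite{G2}).

Let $\cL^{tw}$ and $L^{tw}$ denote the twisted cone and fundamental solution.
Let $\cL^F$ and $L^F$ denote the untwisted ones, with the term of degree
$\beta$ multiplied by
$$
y_0^\beta=\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta}.
$$
We need the following form of the quantum Riemann--Roch theorem
(\cite[Corollary 4]{CG}; for almost K\"ahler targets see
\cite[Appendix B]{Co}).

\begin{theorem}\label{qrr}
There are even classes $\eta\in H^{\geq4}(F)[\lambda^{-1}]$ and
$\Delta_+\in1+\lambda^{-1}H^*(F)[z][[\lambda^{-1}]]$ such that
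$\cL^{tw}=\Delta\cL^F$, where $\Delta=e^{\eta/z}\Delta_+$. On tangent spaces
this reads
$$
L^{tw}(\sigma)=\Delta\,L^F(\sigma')\,R'(z),
$$
where $\sigma'$ is a function of $\sigma$ and $R'$ is an invertible power
series in $z$. At $T=0$ one has $\sigma'=\sigma-\eta$ and $R'=\Delta_+^{-1}$.
\end{theorem}

\section{Atoms of symplectic manifolds}\label{s3}

The notion below is adapted from \cite{KKPY}.

\subsection{Connections and their summands}
Let $\cO$ be a $\C$-algebra with commuting derivations $\partial_i$. A
\emph{connection} over $\cO$ is a $\Z/2$-graded finite projective
$\cO[[z]]$-module with even $\C[[z]]$-linear operators $D_i$ such that
$$
D_i(fv)=z\partial_i(f)v+fD_i(v),\qquad [D_i,D_j]\in\cO[[z]] .
$$
An isomorphism is required to intertwine the $D_i$ up to the addition of
elements of $\cO[[z]]$. In other words, we disregard twists of rank one.

The next lemma is well known (cf. \cite{KKPY}).

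\begin{lemma}\label{l-split}
Let $D_i=z\partial_i+C_i$ be commuting operators, where the $C_i$ are matrices
over $\cO$. Suppose that $P=v^0+\sum v^iC_i$ is idempotent, with
$v^0,v^i\in\cO$. Then there is a unique idempotent matrix $\Pi$ over
$\cO[[z]]$ which commutes with all the $D_i$ and equals $P$ modulo $z$.
\end{lemma}

\pf Put $D=v^0+\sum v^iD_i$, so that $D\equiv P$ modulo $z$. Call a matrix $X$
off-diagonal if $PXP=(1-P)X(1-P)=0$. Such a matrix satisfies $[P,[P,X]]=X$.

Suppose that $\Pi$ is an idempotent lift of $P$ and that
$[D,\Pi]=z^kX+O(z^{k+1})$ with $k\geq1$. The relation $\Pi^2=\Pi$ shows that
$X$ is off-diagonal. Conjugating $\Pi$ by $1+z^kX$ removes the term $z^kX$.
Starting from $\Pi=P$, we obtain in the limit a lift with $[D,\Pi]=0$.

Now suppose that $[D_i,\Pi]=z^kX_i+O(z^{k+1})$ for all $i$. The $X_i$ are
off-diagonal. The operator $[D,D_i]$ is $z$ times a combination of $1$ and the
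$D_j$. So the Jacobi identity gives $[P,X_i]=0$, and hence $X_i=0$. Thus $\Pi$
commutes with every $D_i$.

The leading term of the difference of two solutions is off-diagonal and
commutes with $P$. So it vanishes. \eop

\subsection{Analytic continuation}
Let $\Lambda$ be the Novikov field of series $\sum a_iT^{r_i}$ with $a_i\in\C$
and real exponents $r_i\to\infty$. The letter $\Omega$ denotes a complete
algebraically closed valued extension of $\Lambda$.

A \emph{germ} is a nonzero connection over
$\Omega[[\epsilon_1,\ldots,\epsilon_k]]$ with the following property: on the
fiber at $\epsilon=z=0$, the identity and the $D_i$ span a commutative local
algebra $\fa$.

Let $A$ be a smooth integral affinoid $\Lambda$-algebra with commuting
derivations $\partial_i$ that form a basis of its tangent module. Let $K'$ be a
finite extension of its fraction field. Thus $K'$ is the function field of an
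irreducible analytic space. A \emph{family} is a nonzero connection over $K'$
such that, modulo $z$, the identity and the $D_i$ span a commutative local
algebra with residue field $K'$. A \emph{generic point} is a
$\Lambda$-embedding $K'\to\Omega$ which is continuous on $A$. Taylor expansion
at a generic point turns a family into a germ.

\begin{defn}\label{d-atom}
An atom is a class of germs under the equivalence relation generated by
\begin{enumerate}
\item isomorphism, and extension of the valued field $\Omega$;
\item pull-back by a formal map, provided that $\fa$ is unchanged;
\item analytic continuation, that is, passing between two generic points of
one family.
\end{enumerate}
\end{defn}

In (3) the connection must be defined in every direction of the base. So one
cannot deform a germ by varying an auxiliary parameter. The even and odd ranks
of a germ, and the dimensions of the powers of the maximal ideal of $\fa$,
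depend only on its atom.

\subsection{The class $[M]$}\label{s33}
Let $(M,\omega)$ be closed and connected. Use coordinates on $H^2(M;\R)$ given
by a basis of $H_2(M;\Z)/\mathrm{torsion}$, and let $B$ be a small box, possibly
degenerate, containing $[\omega]$. Let $t=\sum t_a\varphi_a$ range over the
even cohomology of degree at least $4$. Define
$$
A_B=\Big\{\sum a_{\beta,I}\,y^\beta t^I\ :\ a_{\beta,I}\in\Lambda,\quad
\mathrm{val}(a_{\beta,I})+\min_{\xi\in B}\xi(\beta)\to\infty\Big\}.
$$
This is a smooth integral affinoid algebra. The big quantum product
$$
(\alpha*\alpha',\alpha'')=\sum_{\beta,n}\frac{y^\beta}{n!}
\langle\alpha,\alpha',\alpha'',t,\ldots,t\rangle_{0,n+3,\beta}
$$
is defined over $A_B$. Indeed, the term of each $\beta$ is polynomial in $t$ by
the dimension axiom. Convergence follows from Gromov compactness, because the
vertices of $B$ are represented by forms taming one almost complex structure.
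The quantum connection is a connection over $A_B$, with logarithmic derivatives
in the directions $y$.

Let $x:A_B\to\Omega$ be continuous and injective, and let $QH^{ev}(M)_x$ be the
even quantum cohomology at $x$. By Lemma \ref{l-split}, each primitive
idempotent of this algebra determines a germ. We define $[M]$ to be the sum of
their atoms.

This sum is independent of $x$. Each primitive idempotent over the fraction
field of $A_B$ gives a family over its residue field $K'$. The germs at $x$ are
the germs of these families at the extensions of $x$ to $K'$. Moreover, a
generic point of a smaller box is generic for $B$. Hence $[M]$ is independent
of $B$ and is invariant under deformation of $\omega$.

All germs of rank one give the same atom $[pt]$. The big quantum cohomology is
\emph{generically semisimple} exactly when $[M]$ is a multiple of $[pt]$.

\section{Gromov--Witten theory near the fixed components}\label{s4}

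Let $R=\Lambda\langle\lambda,\tau_a/T\rangle$ be the Tate algebra in $\lambda$
and the rescaled even variables. It is a normal domain, and we denote its
fraction field by $K$. Equivariant invariants are polynomials in $\lambda$. So
the quantum product of \S\ref{s21} makes
$$
\A=H^{ev}_{S^1}(W)\otimes_{\C[\lambda]}R
$$
a finite free commutative $R$-algebra.

Let $u_a$ be indeterminates. From now on, $\Omega$ is the Novikov field over an
algebraic closure of $\C((\lambda^{-1}))(u_a)$. We embed $R$ in $\Omega$ by
$\tau_a\mapsto Tu_a$. This embedding is an isometry for the Gauss norm.

\subsection{Restriction of the fundamental solution}
We expand the coefficient of each monomial $T^r\tau^I$ in $L$ as a Laurent
series at $z=0$, with coefficients in $\C((\lambda^{-1}))$. The following
argument is due to Givental and Brown (\cite{G1}, \cite{Br}).

\begin{lemma}\label{l-rest}
For each $F$ there are a series $\sigma_F(\tau)$ with values in $H^{ev}(F)$,
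and a linear map $\Phi_F$ without poles at $z=0$, such that
\begin{equation}\label{e-rest}
(L\alpha)|_F=\Delta\,L^F(\sigma_F)\,\Phi_F(\alpha).
\end{equation}
At $T=0$ one has $\sigma_F=\tau|_F-\eta$ and
$\Phi_F(\alpha)=\Delta_+^{-1}\alpha|_F$.
\end{lemma}

\pf By the string equation,
$$
zL(1)=z+\tau+\sum_b\la\tfrac{\phi_b}{z-\psi}\ra\phi^b .
$$
We restrict to $F$ and localize. The first marked point then maps to $F$, and
the fixed loci are of two kinds.

In the first kind, this point lies on a component that covers a gradient
sphere. The class $\psi$ is then a nonzero multiple of $\lambda$ plus a
nilpotent class, so the contribution is a power series in $z$. Let $t(z)$ be
the sum of $\tau|_F$ and all these contributions.

In the second kind, the point lies on a maximal connected subcurve $\Sigma$
that maps to $F$. The subcurve carries the other marked points that lie on it,
and a curve of the first kind is attached at each node joining $\Sigma$ to the
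rest. These nodes have nonzero weight. By \S\ref{s22}, the marked points and the
attached curves combine into insertions $t(-\psi)$ on $\Sigma$. The remaining
part of the virtual normal bundle is the index bundle of $N$.

Hence $zL(1)|_F$ is a series of the form \eqref{e-cone} for the twisted theory.
By \eqref{e-L}, its derivatives are the $L(\phi_a)|_F$ with $a\neq0$. These and
$L(1)|_F$ lie in the tangent space of $\cL^{tw}$. Therefore
$(L\alpha)|_F=L^{tw}(\sigma)R''(\alpha)$, where $R''$ has no pole at $z=0$. At
$T=0$ one has $\sigma=\tau|_F$ and $R''(\alpha)=\alpha|_F$. Now apply Theorem
\ref{qrr}. \eop

\subsection{The sheets over the boundary}

\begin{prop}\label{p-sheets}
Each $F$ has a generic parameter $x_F$ with values in $\Omega$ such that the
following hold.
\begin{enumerate}
\item There is an isomorphism of algebras
$\A\otimes_R\Omega\cong\prod_FQH^{ev}(F)_{x_F}$.
\item Let $e$ be a primitive idempotent of the factor $F$. The germ that $e$
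cuts out of the connection of $W$ in the directions $\tau$ has the same atom as
the germ that it cuts out of the connection of $F$.
\item Every eigenvalue of $E$ on the factor $F$ is $c_F\lambda$ plus an element
of positive valuation.
\end{enumerate}
\end{prop}

\pf Substitute $\tau_a=Tu_a+\epsilon_a$. All the series in Lemma \ref{l-rest}
then converge in $\Omega[[\epsilon]]$, coefficientwise in $z$. By the divisor
equation, $\sigma_F$ corresponds to the parameters
$$
y^\beta=T^{\omega(\beta)}\,y_0^\beta\,e^{\sigma_F^{(2)}\cdot\beta},\qquad
t=\sigma_F^{(\geq4)}
$$
of \S\ref{s33}, with $B=\{[\omega|_F]\}$. Here superscripts denote
cohomological degree. Let $g_F$ be this map, and let $x_F$ be its value at
$\epsilon=0$.

Modulo positive valuation, the differential of $g_F$ is restriction to $F$
followed by projection away from $H^0(F)$. This is surjective because $\lambda$
is invertible. So $g_F$ is a submersion, both at $\epsilon=0$ and at $\tau=0$.

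To see that $x_F$ is generic, suppose that $f\in A_B$ vanishes at $x_F$. The
$u_a$ are algebraically independent, so $f\circ g_F$ vanishes identically in
$\tau$. Then the Taylor series of $f$ at $g_F(0)$ is zero, and so $f=0$.

Differentiating \eqref{e-rest} and using \eqref{e-L} for both $W$ and $F$, we
get
\begin{equation}\label{e-int}
\big(z\partial_a+(\partial_a\sigma_F)*\big)\circ\Phi_F=\Phi_F\circ D_a .
\end{equation}
The map $\Phi=\bigoplus_F\Phi_F$ is invertible, because it is invertible modulo
$z$, $\epsilon$ and positive valuation. At $z=0$, equation \eqref{e-int} shows
that conjugation by $\Phi$ embeds $\A\otimes\Omega$ in
$\prod_FQH^{ev}(F)_{x_F}$. The dimensions agree, and (1) follows.

The component $\sigma_F^{(0)}$ contributes only a scalar to \eqref{e-int}. By
the uniqueness in Lemma \ref{l-split}, $\Phi$ identifies the first germ in (2)
with the pull-back of the second by the submersion $g_F$. This proves (2).

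Modulo positive valuation, $E$ is the cup product with $c$. On the factor $F$ it
therefore reduces to the cup product with $c|_F$, which is $c_F\lambda$ plus a
nilpotent class. This proves (3). \eop

We call a primitive idempotent of $\A\otimes\Omega$ a \emph{sheet}. Each sheet
belongs to exactly one fixed component. Two sheets are \emph{conjugate} if they
are summands of the same primitive idempotent of $\A\otimes K$.

\section{A vanishing result for conjugate sheets}\label{s5}

\subsection{The shift operator}\label{s51}
We recall the equivariant form of Seidel's construction (\cite{Se},
\cite{BMO}, \cite{I1}). Let
$$
\hat W=(W\times S^3)/S^1,\qquad h\cdot(x,v)=(h^{-1}x,hv).
$$
This is a Hamiltonian fibration over $\PP^1$ with fiber $W$. A two-torus acts
on it by
\begin{equation}\label{e-act}
(h_1,h_2)[x,v_0,v_1]=[h_1x,v_0,h_2^{-1}v_1].
\end{equation}
Its equivariant parameters are $\lambda$ and $z$. The weight of the base is
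$-z$ at $0=[1,0]$ and $z$ at $\infty$. A class $\alpha\in H^*_{S^1}(W)$ induces
an equivariant class $\hat\alpha$ on $\hat W$. In the basis $\hat\phi_a$, the
theory of the fiber over $0$ is that of $W$. The theory of the fiber over
$\infty$ is obtained from it by the substitution
$$
\vartheta=e^{-z\partial_\lambda}:\ \lambda\mapsto\lambda-z .
$$

Let $\iota_0$ and $\iota_\infty$ be the inclusions of these two fibers, and let
$\hat\omega$ be the coupling class. Define a matrix $S$ by
$$
(\phi_a,S\phi_b)=\sum_{\gamma,n}\frac{T^{\hat\omega(\gamma)}}{n!}
\langle\iota_{0*}\phi_a,\iota_{\infty*}\phi_b,\hat\tau,\ldots,\hat\tau
\rangle^{\hat W}_{0,n+2,\gamma},
$$
where $\gamma$ runs over the classes of degree one over $\PP^1$. The invariants
are polynomials in $\lambda$ and $z$. By Gromov compactness, the entries of $S$
lie in $R[[z]]$. Write $S=S_0+zS_1+\cdots$ and $\mu=\mathrm{diag}(|\phi_a|)$.

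\begin{lemma}\label{l-shift}
The matrix $S_0$ is quantum multiplication by a unit $s\in\A$. Moreover,
\begin{align}
z\partial_aS+C_aS&=S\,\vartheta(C_a),\label{e-flat}\\
(\lambda\partial_\lambda+z\partial_z+\E)S&=[S,\mu].\label{e-hom}
\end{align}
\end{lemma}

\pf We localize as in \cite{I1}. A fixed stable map consists of the constant
section through a point of some $F$, together with fixed stable maps in the two
fibers. Summing over the latter gives $L(\lambda,-z)\phi_a|_F$ and
$L(\lambda-z,z)\phi_b|_F$.

Let $a_F$ be the value of $\hat\omega$ on the constant section. A summand of
$N$ of weight $w$ has degree $-w$ on this section. Computing its index, and
using the second identity in \eqref{e-L}, we find
\begin{equation}\label{e-S}
(LS\phi_b)|_F=T^{a_F}\,\Gamma_F\cdot\vartheta\big((L\phi_b)|_F\big),\qquad
\Gamma_F=\prod_{w,\rho}
\frac{\prod_{j>-w}(\rho+w\lambda+jz)}{\prod_{j>0}(\rho+w\lambda+jz)} .
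\end{equation}
Here $\rho$ runs over the Chern roots of $N_w$, and all but finitely many
factors cancel.

The factor $T^{a_F}\Gamma_F$ is independent of $\tau$. So differentiating
\eqref{e-S} gives \eqref{e-flat}, for odd as well as even $a$. Setting $z=0$
shows that $S_0$ commutes with all quantum multiplications. Hence $S_0=s*$ with
$s=S_0(1)$.

The fibration defined by $h\cdot(x,v)=(hx,hv)$ gives a matrix $S^-$ over
$R[[z]]$. It satisfies \eqref{e-S} with $\vartheta^{-1}$, $-a_F$ and
$\vartheta^{-1}(\Gamma_F)^{-1}$ in place of $\vartheta$, $a_F$ and $\Gamma_F$.
It follows that $S\,\vartheta(S^-)=1$, so $s$ is a unit.

Finally, consider an invariant in $(\phi_a,S\phi_b)$ whose extra insertions are
$\hat\phi_{i_1},\ldots,\hat\phi_{i_n}$. The vertical first Chern class of
$\hat W$ is $\hat c$. So the invariant is homogeneous in $(\lambda,z)$ of
degree
$$
|\phi_a|+|\phi_b|-m-\hat c(\gamma)+\sum_k(|\phi_{i_k}|-1).
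$$
By the divisor equation, $\sum c^a\partial_a$ multiplies the terms of class
$\gamma$ by $\hat c(\gamma)$. The pairing $(\phi_a,\phi_{a'})$ has degree
$|\phi_a|+|\phi_{a'}|-m$. These facts give \eqref{e-hom}. \eop

\subsection{The weights of conjugate sheets}

\begin{theorem}\label{t-van}
Let $e_1,\ldots,e_d$ be a conjugacy class of sheets, and let $e_j$ belong to the
component $F_j$. Then
$$
c_{F_1}+\cdots+c_{F_d}=0 .
$$
\end{theorem}

\pf All matrices in this proof act on $\A\otimes K$. Let $P$ be multiplication
by $e_1+\cdots+e_d\in\A\otimes K$, and put
$$
\delta=\det(S_0|_{\mathrm{im}\,P}),\qquad h=\tr(PE).
$$
The eigenvalues of $S_0$, $S_0^{-1}$ and $E$ are integral over the normal ring
$R$. Hence $h\in R$, and $\delta$ is a unit of $R$.

For any derivation $\partial$ of $K$, the matrix $\partial P$ is off-diagonal.
Since $C_a$ and $S_0$ commute with $P$, we have
$$
\partial\tr(PC_a)=\tr(P\,\partial C_a),\qquad
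\delta^{-1}\partial\delta=\tr(PS_0^{-1}\partial S_0).
$$
The coefficient of $z$ in \eqref{e-flat} is
$$
\partial_aS_0+[C_a,S_1]=-S_0\,\partial_\lambda C_a .
$$
Multiply by $PS_0^{-1}$ and take the trace. The commutator drops out, because
$PS_0^{-1}$ commutes with $C_a$. Therefore
$$
\delta^{-1}\partial_a\delta=-\partial_\lambda\tr(PC_a).
$$
The $\E^a$ do not involve $\lambda$, so
$\delta^{-1}\E\delta=-\partial_\lambda h$.

The same operation, applied to \eqref{e-hom} at $z=0$, gives
$(\lambda\partial_\lambda+\E)\delta=0$. Consequently
$$
\partial_\lambda h=\lambda\,\delta^{-1}\partial_\lambda\delta\ \in\ \lambda R .
$$
In particular, the coefficient of the monomial $\lambda$ in the series $h$ is
zero.

On the other hand, conjugate sheets cut out local algebras of the same
dimension $\ell$. By Proposition \ref{p-sheets}(3), the element
$$
h-\ell\,(c_{F_1}+\cdots+c_{F_d})\,\lambda
$$
has positive valuation in $\Omega$. The embedding $R\to\Omega$ is an isometry,
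so every coefficient of this series has positive valuation. Its coefficient of
$\lambda$ is the integer $-\ell\sum_j c_{F_j}$, which must therefore be zero.
\eop

\subsection{The atoms of conjugate sheets}
Conjugate sheets lie on one irreducible space, but the quantum connection has
no component in the direction $\lambda$. The logarithm of the shift operator
supplies this component.

\begin{prop}\label{p-conj}
Conjugate sheets have the same atom.
\end{prop}

\pf Let $K'$ be the residue field of the local factor of $\A\otimes K$ that
defines the conjugacy class. The map from $\A$ to $K'$ singles out a primitive
idempotent $e\in\A\otimes K'$ with residue field $K'$. The sheets in the class
are the images of $e$ under the $K$-embeddings $K'\to\Omega$.

Let $\Pi$ be the lift of $e*$ given by Lemma \ref{l-split}, acting on both even
and odd classes. Let $\mathcal H$ be its image. By \eqref{e-flat}, the
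invertible operator $S\circ\vartheta$ commutes with the $D_a$. Conjugating
$\Pi$ by it gives another lift of $e*$ with the same properties. By uniqueness,
$S\circ\vartheta$ preserves $\mathcal H$.

Let $\bar s\in K'$ be the residue of $s$, and consider on $\mathcal H$ the
operator
$$
U=\bar s^{-1}\,S\circ\vartheta .
$$
Modulo $z$, the operator $U-1$ is multiplication by a nilpotent element. Thus
$D_\lambda=-\log U$ converges $z$-adically. Modulo each power of $z$, the
operator $U^k$ is a polynomial in $k$ whose derivative at $k=0$ is
$-D_\lambda$.

For integers $k\geq0$, and for $f\in K'[[z]]$ and $v\in\mathcal H$, we have
$$
U^k(fv)=\vartheta^k(f)\,U^kv,\qquad
U^kD_aU^{-k}=D_a+z\sum_{i=0}^{k-1}\vartheta^i(\bar s^{-1}\partial_a\bar s).
$$
Modulo each power of $z$, these are polynomial identities in $k$, and we
differentiate them at $k=0$. The first shows that $D_\lambda$ satisfies the
Leibniz rule for $z\partial_\lambda$. The second shows that $[D_\lambda,D_a]$ is
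a scalar. Modulo $z$, the operator $D_\lambda$ is multiplication by an element
of $e(\A\otimes K')$.

Hence $(\mathcal H,D_a,D_\lambda)$ is a family over $K'$. Take its germ at an
embedding $K'\to\Omega$, and restrict it to the directions $\tau$. The
restriction leaves $\fa$ unchanged, and it gives the germ of the corresponding
sheet. So all these germs have the same atom. \eop

\section{Proof of the main theorems}\label{s6}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{p-sheets}, $[F]$ is the sum of the atoms of the sheets
belonging to $F$. Arrange $\sum_Fc_F[F]$ by conjugacy classes of sheets. By
Proposition \ref{p-conj}, each class contributes a multiple of a single atom.
By Theorem \ref{t-van}, the multiple is zero. This proves the first identity.

Now give $\hat W$ the sum of the coupling form and a large multiple of the area
form of $\PP^1$. Let the circle act through the elements $(1,h^{-1})$ in
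\eqref{e-act}. This action is Hamiltonian. The fiber over $0$ is a fixed
component with normal weight $1$. The other fixed components are the manifolds
$F$ in the fiber over $\infty$. Their weights are those of $F\subset W$,
together with the weight $-1$ of the base.

The first identity for $\hat W$ therefore reads
$$
[W]+\sum_F(c_F-1)[F]=0 .
$$
Subtracting the first identity for $W$ gives $[W]=\sum_F[F]$. \eop

\subsection{Proof of Theorem \ref{t-surgery}}\label{s62}
In each case we apply the first identity of Theorem \ref{main}.

For (1), rotate the second factor of $M\times\PP^1$, with its minimum at $0$.
Let $W$ be a small equivariant blow-up along $Z\times\{0\}$. Up to deformation
of the symplectic forms, the fixed components are $\tilde M$, $Z$ and $M$. Their
weights are $(1)$, $(1,-1,\ldots,-1)$ with $r$ negative entries, and $(-1)$.
Hence $[\tilde M]+(1-r)[Z]-[M]=0$.

For (2), take $W=\PP(V\oplus\C)$, with weight one on $V$. The fixed components
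are $M$, with $c_F=r$, and $\PP(V)$, with $c_F=-1$.

For (3), take the symplectic cut of $\{H\leq a\}$. Its maximum is $M_a$, with
weight $-1$. \eop

\subsection{Proof of Theorem \ref{t-ss}}
Statement (1) follows from $[W]=\sum_F[F]$, since all multiplicities are
nonnegative. So does the first assertion of (2). In a semisimple commutative
algebra, the nonzero class $pt$ has $pt*pt\neq0$. This gives the second
assertion.

Under the assumption of (3), $[W]$ contains $[pt]$. So the generic quantum
cohomology has a summand of rank one. The existence of such a summand persists
on a nonempty Zariski open subset of $\mathrm{Spec}\,A_B$, where
$B=\{[\omega]\}$. This subset contains a $\Lambda$-point. The point is a
deformation of the quantum product by an even class whose coefficients have
nonnegative valuation. For any closed symplectic manifold, a factor $\Lambda$ in
such a deformation yields a Calabi quasimorphism on the universal cover of the
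Hamiltonian group (\cite{FOOO}; see also \cite{U}). \eop

\begin{remark}
If all fixed points are isolated, then all the normal bundles in $W$ and
$\hat W$ are trivial. Theorem \ref{qrr} is elementary for trivial bundles. So
Theorem \ref{t-ss}(2) uses only the axioms and the localization formula.
\end{remark}

\subsection{Proof of Theorem \ref{t-ruan}}
Recall that $M$ is \emph{non-uniruled} if all genus zero invariants with
$\beta\ne0$ and a point insertion vanish. The corresponding descendant
invariants then vanish too, and the property is birationally invariant
(\cite{HLR}).

For a non-uniruled $M$, restriction to a point is a character of the big
quantum cohomology. It singles out one local factor, whose atom we call
\emph{principal}. This atom is invariant under deformation.

\begin{lemma}\label{l-tw}
If a fixed component $F$ is non-uniruled, then its twisted descendant
invariants with $\beta\ne0$ and a point insertion vanish.
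\end{lemma}

\pf Restriction to a point maps $\cL^F$ into the cone of a point. The operator
$\Delta$ restricts to an invertible scalar series without poles in $z$, and
such a series preserves that cone. So $\cL^{tw}$ also restricts into the cone
of a point.

An element of that cone is determined by its nonnegative part in $z$. Hence the
terms of \eqref{e-cone} with $\beta\neq0$ restrict to zero, for every $t(z)$.
The divisor equation separates the classes $\beta$ of equal area. \eop

\begin{prop}\label{p-princ}
If $M$ is non-uniruled and $\tilde M$ is a blow-up of $M$, then $M$ and
$\tilde M$ have the same principal atom.
\end{prop}

\pf Take $W$ as in the proof of Theorem \ref{t-surgery}(1), with minimum
$F=\tilde M$ and maximum $F'=M$. Both have real codimension two. So exactly one
gradient sphere passes through each of their points. Choose a generic $p\in F$.
Its gradient sphere $\Sigma$ ends at a point $p'\in F'$. Put
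$$
\fk=\{\alpha\in\A\otimes K\ :\ \alpha|_p=\alpha|_{p'}=0\}.
$$
This subspace has codimension two.

We claim that a descendant invariant of $W$ vanishes if it has one insertion
from $\fk$ and another insertion equal to the equivariant class $[p]$ or
$[p']$. To see this, localize, and split the fixed curves at all nodes that
join a gradient sphere to $F$ or $F'$. These nodes have nonzero weight, because
$F$ and $F'$ are extremal.

By Lemma \ref{l-tw}, a subcurve in $F$ or $F'$ that carries a point class
contributes only if its degree is zero. In that case the point constraint
passes to each of its nodes and marked points. A gradient sphere through $p$ or
$p'$ must be $\Sigma$, and its other end imposes a point constraint on the next
subcurve. By induction over the dual tree, only maps with image in $\Sigma$
contribute. The insertion from $\fk$ vanishes on these maps, and the claim
follows.

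The claim shows that $\fk$ is an ideal of $\A\otimes K$. It also shows that
$(L\alpha)|_p=0$ for $\alpha\in\fk$. Since $F$ is non-uniruled, \eqref{e-rest}
restricts at $p$ to
$$
(L\alpha)|_p=e^{\sigma_F^{(0)}/z}\cdot\Delta_+|_p\cdot\Phi_F(\alpha)|_p .
$$
Hence $\Phi_F(\alpha)|_p=0$ for $\alpha\in\fk$.

Let $\chi:\A\otimes K\to\Omega$ be the character of the principal sheet of $F$.
By \eqref{e-int}, at $z=0$ we have
$$
\Phi_F(\alpha)|_p=\chi(\alpha)\,\Phi_F(1)|_p,\qquad \Phi_F(1)|_p\neq0 .
$$
So $\chi$ vanishes on $\fk$. The same holds for the principal character $\chi'$
of $F'$.

The algebra $(\A\otimes K)/\fk$ has dimension two, so $\chi$ and $\chi'$ are
its only characters. Thus the conjugacy class of $\chi$ is either $\{\chi\}$ or
$\{\chi,\chi'\}$. Since $c_F=1$, Theorem \ref{t-van} excludes the first case.
Now apply Proposition \ref{p-conj}. \eop

Let $M$ be minimal. An invariant with $\beta\neq0$ and a point insertion can be
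nonzero only if $c_1(\beta)\geq2$. So $M$ is non-uniruled.

Moreover, the parameter $t$ has degree at least $4$, and only classes with
$c_1(\beta)\leq0$ occur in the quantum product. By the dimension axiom, every
component of $\alpha*\alpha'$ has degree at least $\deg\alpha+\deg\alpha'$. The
big quantum cohomology is therefore a local ring, and $[M]$ is the principal
atom. The same holds for $M'$.

Finally, join $M$ to $M'$ by deformations, blow-ups and blow-downs. All
manifolds in the chain are non-uniruled. By Proposition \ref{p-princ}, the
principal atom is constant along the chain. Hence $[M]=[M']$. \eop

\begin{thebibliography}{KKPY}

\bibitem[Ba]{Ba} A. Bayer, \emph{Semisimple quantum cohomology and blowups},
Int. Math. Res. Not. (2004).

\bibitem[BMO]{BMO} A. Braverman, D. Maulik, A. Okounkov, \emph{Quantum
cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[Br]{Br} J. Brown, \emph{Gromov--Witten invariants of toric
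fibrations}, Int. Math. Res. Not. (2014).

\bibitem[CL]{CL} B. Chen, A.-M. Li, \emph{Symplectic virtual localization of
Gromov--Witten invariants}, arXiv:math/0610370.

\bibitem[CLZ]{CLZ} B. Chen, A.-M. Li, G. Zhao, \emph{Ruan's conjecture on
singular symplectic flops}, arXiv preprint (2008).

\bibitem[CCL]{CCL} T.-C. Chen, J.-H. Chong, H.-W. Lin, \emph{Quantum invariance
under non-smooth toric flops of the simplest type}, arXiv:2608.24066.

\bibitem[Co]{Co} T. Coates, \emph{Riemann--Roch theorems in Gromov--Witten
theory}, Ph.D. thesis, Berkeley (2003).

\bibitem[CG]{CG} T. Coates, A. Givental, \emph{Quantum Riemann--Roch, Lefschetz
and Serre}, Ann. of Math. 165 (2007).

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Spectral
invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer.
Math. Soc. 260 (2019).

\bibitem[G1]{G1} A. Givental, \emph{Equivariant Gromov--Witten invariants},
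Int. Math. Res. Not. (1996).

\bibitem[G2]{G2} A. Givental, \emph{Symplectic geometry of Frobenius
structures}, in Frobenius Manifolds, Vieweg (2004).

\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual
classes}, Invent. Math. 135 (1999).

\bibitem[GYY]{GYY} Z. Gu, S. Yu, T. Y. Yu, \emph{Quantum cohomology of
variations of GIT quotients and flips}, arXiv preprint (2025).

\bibitem[GS]{GS} V. Guillemin, S. Sternberg, \emph{Birational equivalence in
the symplectic category}, Invent. Math. 97 (1989).

\bibitem[Hi]{Hi} A. Hirschi, \emph{Properties of Gromov--Witten invariants
defined via global Kuranishi charts}, arXiv:2312.10625.

\bibitem[HLR]{HLR} J. Hu, T.-J. Li, Y. Ruan, \emph{Birational cobordism
invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem[I0]{I0} H. Iritani, \emph{Convergence of quantum cohomology by quantum
Lefschetz}, J. Reine Angew. Math. 610 (2007).

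\bibitem[I1]{I1} H. Iritani, \emph{Shift operators and toric mirror theorem},
Geom. Topol. 21 (2017).

\bibitem[I2]{I2} H. Iritani, \emph{Quantum cohomology of blowups},
arXiv:2307.13555.

\bibitem[IK]{IK} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective
bundles}, arXiv:2307.03696.

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu,
\emph{Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.

\bibitem[LLW]{LLW} Y.-P. Lee, H.-W. Lin, C.-L. Wang, \emph{Flops, motives, and
invariance of quantum rings}, Ann. of Math. 172 (2010).

\bibitem[LR]{LR} A.-M. Li, Y. Ruan, \emph{Symplectic surgery and Gromov--Witten
invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

\bibitem[McD]{McD} D. McDuff, \emph{Hamiltonian $S^1$-manifolds are uniruled},
Duke Math. J. 146 (2009).

\bibitem[McL]{McL} M. McLean, \emph{Birational Calabi--Yau manifolds have the
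same small quantum products}, Ann. of Math. 191 (2020).

\bibitem[R]{R} Y. Ruan, \emph{Surgery, quantum cohomology and birational
geometry}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and
invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Te]{Te} C. Teleman, \emph{Gauge theory and mirror symmetry},
Proceedings of the ICM, Seoul (2014).

\bibitem[U]{U} M. Usher, \emph{Deformed Hamiltonian Floer theory, capacity
estimates and Calabi quasimorphisms}, Geom. Topol. 15 (2011).

\end{thebibliography}
\end{document}
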